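\documentclass[aps,prb,onecolumn,notitlepage,amsmath,amssymb]{revtex4-1}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Rayleigh Law for the Excitations of Atomic Vibrations in Amorphous Solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vibrational mode of an amorphous solid is a packet of plane waves. We prove quantitative results on this packet at low frequency, for three-dimensional harmonic solids whose atomic positions, masses and force constants are random with a finite correlation range. The solid is assumed to be uniformly stable, but the disorder need not be weak. For every $\delta>0$, a plane wave of small wave number $k$ stays coherent up to the time $k^{-4+\delta}$. For $k^{-2}\ll t\le k^{-4+\delta}$ it loses coherence at the Rayleigh rate $\Gamma\propto k^4$, and we obtain the exact coefficient in terms of the static non-affine response. With probability close to one, every mode of small frequency $\omega$ is concentrated on three shells of thickness $\omega^{4-\delta}$ in the reciprocal space, and no such mode is confined to a radius $\omega^{-4+\delta}$ around a given atom. For disorder of finite strength, the best exponent proved earlier for this time and this length, in continuous media, was $5/2$ in place of $4$.
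\begin{description}
\item[Keywords] atomic vibrations; amorphous solid; wave packet; Rayleigh scattering; localization length
\end{description}
\end{abstract}

\maketitle

\section{Introduction}
In a harmonic crystal a phonon has a sharp wave vector and lives forever~\cite{born}. In an amorphous solid a plane wave is spread over many normal modes, and each normal mode over many plane waves. Sound still propagates because this spreading becomes small at low frequency. How small it becomes decides the mean free path of sound, and with it the heat carried by long waves.

Much of what is known comes from lattice dynamics on supercells, which led to the distinction between propagons, diffusons and locons~\cite{allen} and to the plane-wave analysis of the modes~\cite{taraskin}. Wan~\cite{wan} rewrote the equations of motion in terms of a continuous wave vector and distinguished collective excitations from local ones. For a silicon sample of 4096 atoms, Wan found that the collective excitations form wave packets along broadened acoustic branches, and reported that local excitations of higher frequency have longer decay lengths. That work gives no law for the width of a packet or for the size of a local excitation.

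The expected law is Rayleigh's, a damping rate $\Gamma\propto k^4$~\cite{klemens}. Fluctuating elasticity relates its coefficient to the variance of the elastic moduli~\cite{schirmacher,kapteijns}, while microscopic theories stress the non-affine motion of the atoms~\cite{szamel,baggioli}. A logarithmic enhancement has also been reported and attributed to long-range correlations~\cite{gelin}. These results rest on simulations or on approximations without error bounds.

Rigorous work reaches the scattering time when the disorder is weak. Lukkarinen and Spohn derived the kinetic equation of a crystal with slightly random masses~\cite{ls}. For the weakly disordered Anderson model, the eigenfunctions are known to lie on thin shells in the reciprocal space~\cite{ssw,bdh1}, and diffusion has been established beyond the scattering time~\cite{bdh2}. The sharpest results on the static averaged Green function also assume small contrast~\cite{bourgain,lemm}. An amorphous solid has no such small parameter, since the local strain differs from the average strain by a relative amount of order one at every wavelength.

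For disorder of finite strength, the closest results come from the long-time homogenization of continuous media~\cite{bg,dgr,dg}. The strongest known to us are those of Duerinckx and Gloria~\cite{dg}. In three dimensions they prove dispersive estimates up to times $k^{-5/2+\delta}$ and the lower bound $\omega^{-5/2+\delta}$ on the size of a localized mode. This approach uses a hierarchy of correctors that terminates in a random medium, and it leaves open whether ballistic motion lasts longer~\cite{dgr}. It gives no damping rate.

In this study we obtain the exponent $4$ for an atomistic solid with vector displacements and disorder of any finite strength, together with the exact Rayleigh coefficient. We expand neither in the disorder nor in correctors. We show that a small density of states forces the response to a plane wave to be nearly a plane wave, and that this in turn forces the density of states to be small. Iterating the two statements brings the frequency resolution down to $\omega^{4-\delta}$. The work is entirely analytical, and the proofs are given in the Appendices.

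\section{Theory}
We consider an infinite solid in three dimensions. Atom $l$ has mass $M_l$, equilibrium position $R_l$ and displacement $r_l$. With $M$ the mass matrix and $H$ the matrix of force constants, the equation of motion is
\begin{equation}
\ddot r=-\cL r,\qquad \cL=M^{-1}H. \label{motion}
\end{equation}
For bookkeeping we divide space into unit cubes, called cells and labeled by $x\in\mathbb Z^3$. The atoms may sit anywhere in the cells. A sample is generated from independent, identically distributed variables $\xi=(\xi_x)$, under the hypotheses of Section~\ref{model}. We write $\E$ for the average over samples, $m_x$ for the mass in cell $x$, and $\rho=\E m_0$.

\subsection{Collective Excitation}
A random field has wave vector $\kappa$ if its value in cell $x$ equals $e^{i\kappa\cdot x}$ times its value in cell $0$ of the sample shifted by $x$. These fields form a Hilbert space $\mathcal H_\kappa$ with
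\begin{equation}
(r,r')=\rho^{-1}\E\sum_{l\in\text{cell }0}M_l\,r_l^\dagger r_l',\qquad \nn{r}^2=(r,r).
\end{equation}
The operator $\cL$ is self-adjoint and nonnegative on $\mathcal H_\kappa$. We put $k=|\kappa|$. The plane wave of polarization $a\in\mathbb C^3$ is $(Ja)_l=e^{i\kappa\cdot R_l}a$, and $J^\dagger J=1$. The spectral measure of $\cL$ in the state $Ja$ tells how this wave is shared among the collective excitations (CEs). For equal masses it is the infinite-volume counterpart of the squared intensity plotted in Ref.~\onlinecite{wan}.

For $z=\omega^2+i\eta$ with $\eta\ne0$, we define the $3\times3$ matrices $\bar G$ and $\Sigma$ by
\begin{equation}
\bar G(\kappa,z)=J^\dagger(\cL-z)^{-1}J=[\Sigma(\kappa,z)-z]^{-1}.
\end{equation}
Here $\bar G$ is invertible because $\Im\bar G=(\bar G-\bar G^\dagger)/2i$ is definite. The dressed plane wave is
\begin{equation}
\chi=(\cL-z)^{-1}J\bar G^{-1}=J+\psi,\qquad J^\dagger\psi=0,\qquad \cL\chi=J\Sigma+z\psi, \label{chi}
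\end{equation}
and $\psi$ is its scattered part. Multiplying the last equation by $J^\dagger$ or by $\chi^\dagger$, and differentiating $\bar G$ in $z$, gives the exact relations
\begin{equation}
\Sigma=J^\dagger\cL\chi=\chi^\dagger\cL\chi-z\psi^\dagger\psi,\qquad
\Im\Sigma=-\eta\,\psi^\dagger\psi,\qquad
\partial_z\Sigma=-\psi_{\bar z}^\dagger\psi_z. \label{ward}
\end{equation}
The damping is thus determined by the size of $\psi$.

\subsection{Local Excitation}
A local excitation (LE) in Ref.~\onlinecite{wan} is a vibration of real frequency that decays away from one atom. We assume no particular profile and call any square-summable solution of $Hr=\omega^2Mr$ an LE. We measure its size by the radius of a ball that holds a fixed fraction of its squared norm.

\section{Details of the model}\label{model}
\subsection{Amorphous Solid}
We make two hypotheses.

(H1) \emph{Short-range disorder.} Each cell contains between $1$ and $n_0$ atoms, with masses between two positive constants. We have $\langle r,Hr'\rangle=\sum_xh_x(r,r')$, where $\langle\cdot,\cdot\rangle$ is the ordinary scalar product. The Hermitian form $h_x$ has bounded real coefficients, involves only atoms within a fixed distance of $x$, and vanishes if one argument is a uniform translation. The form $h_x$, and the masses and relative positions $R_l-x$ in cell $x$, are given by one measurable rule applied to the $\xi_{x+y}$ with $|y|$ below a fixed bound. The $\xi_x$ take values in a Polish space.

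(H2) \emph{Uniform stability.} There is $c>0$ such that, for every sample and every finitely supported $r$,
\begin{equation}
\langle r,Hr\rangle\ge c\sum_{l\sim p}|r_l-r_p|^2,
\end{equation}
where $l\sim p$ means that the two atoms lie in the same cell or in cells sharing a face.

For an example, place a random number of atoms with random masses at random points of each cell. Join all pairs $l\sim p$ by springs whose longitudinal and transverse stiffnesses are random between two positive constants. Since (H2) concerns only the total energy, a single $h_x$ need not be positive, and bond-bending forces and internal stresses are allowed. Marginally stable solids and long-range correlations are excluded.

\subsection{Dynamics Matrix}
We describe cell $x$ by $u_x=(v_x,w_x)\in\mathbb C^{3n_0}$. Here $v_x$ is the displacement of its first atom, and $w_x$ lists the displacements of the others relative to the first. Unused entries of $w_x$ are filled with decoupled oscillators of unit mass and stiffness, which do not affect the atoms. Let $Du=(\nabla v,w)$, where $\nabla$ is the forward difference on $\mathbb Z^3$. We call $Du$ the strain.

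In these coordinates $M$ is block diagonal, and $M$ and $M^{-1}$ are bounded. Every relative displacement entering $h_x$ is a sum of nearby entries of $Du$. Hence (H1) and (H2) give
\begin{equation}
H=D^\dagger AD\ge c\,D^\dagger D, \label{stab}
\end{equation}
where $A$ is a bounded, real symmetric matrix of finite range that depends locally on $\xi$. The operator $D$ is not random.

\subsection{Scattering Amplitude}
Impose the affine displacement $r_l=(\kappa\cdot R_l)a$, denoted by $\ell$, and let the atoms relax. To state this precisely, let $\mathcal P$ be the mean-square closure of $\{D\varphi:\varphi\in\mathcal H_0\}$. By Eq.~(\ref{stab}) and the Lax--Milgram lemma, there is a unique relaxed strain $\gamma_{\kappa,a}\in D\ell+\mathcal P$ with
\begin{equation}
\E\,[p_0^\dagger(A\gamma_{\kappa,a})_0]=0\quad\text{for all }p\in\mathcal P. \label{relax}
\end{equation}
It is linear in $\kappa$ and in $a$. The acoustic matrix $\Lambda(\kappa)$ is defined by
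\begin{equation}
b^\dagger\Lambda(\kappa)a=\rho^{-1}\E\,[(\gamma_{\kappa,b})_0^\dagger(A\gamma_{\kappa,a})_0].
\end{equation}
For a unit vector $n$, let $c_j(n)^2$ and $e_j(n)$, $j=1,2,3$, be the ordered eigenvalues and orthonormal eigenvectors of $\Lambda(n)$. The $c_j$ are the sound velocities. Appendix~\ref{appC} shows that they are positive and that $\gamma$ has finite moments of all orders.

Now replace $\xi_0$ by an independent copy, and mark the quantities of the new sample by a prime. The matrix $A-A'$ has finitely many nonzero entries, and $\Delta m=\sum_x(m_x-m_x')$ is a finite sum. Let $\cF$ be generated by $\xi_0$ and the $\xi_y$ that precede it in lexicographic order. The scattering amplitude is the random matrix $V$ given by
\begin{equation}
b^\dagger V(q,\kappa)a=\rho^{-1}\E\big[\langle\gamma'_{q,b},(A-A')\gamma_{\kappa,a}\rangle-\Delta m\;b^\dagger\Lambda(\kappa)a\;\big|\,\cF\big]. \label{V}
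\end{equation}
It involves static quantities only. Finally, we define the matrix $\Gamma(\kappa,\omega)$ by
\begin{equation}
a^\dagger\Gamma(\kappa,\omega)a=\frac1{16\pi^2}\sum_{j=1}^3\int_{S^2}\frac{dn}{c_j(n)^3}\;\E\Big|e_j(n)^\dagger\,V\Big(\frac{\omega n}{c_j(n)},\kappa\Big)a\Big|^2, \label{Gamma}
\end{equation}
where $dn$ is the surface measure. This matrix is homogeneous of degree four in $(\kappa,\omega)$.

\section{Results}
We assume (H1) and (H2), fix $0<\delta<1$, and take $\omega$ or $k$ sufficiently small. Constants $c,C>0$ may depend on the model and on fixed parameters such as $\delta$. The symbol $o(\cdot)$ refers to the limit of low frequency and is uniform in the direction of $\kappa$. We write $O(\omega^\infty)$ for a quantity that is $O(\omega^p)$ for every $p$.

\subsection{Collective Excitation}
\begin{theorem}\label{thm1}
Fix $K\ge1$. Let $k\le K\omega$ and $z=\omega^2+i\eta$ with $\omega^{5-\delta}\le\eta\le\omega^2$. Then
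\begin{equation}
\psi^\dagger\psi\le C\Big(\omega^2+\frac{\omega^5}{\eta}\Big),\qquad \Sigma(\kappa,z)=\Lambda(\kappa)+o(\omega^2). \label{bound}
\end{equation}
If in addition $\eta/\omega^3\to0$, then
\begin{equation}
-\Im\Sigma(\kappa,z)=\omega\,\Gamma(\kappa,\omega)+o(\omega^5). \label{rayleigh}
\end{equation}
\end{theorem}
The proof occupies Appendices~\ref{appA}--\ref{appC}. Equation~(\ref{rayleigh}) is the Rayleigh law, with no logarithmic factor and with a coefficient valid to all orders in the disorder.

To describe a single branch, let $\Omega_j(\kappa)=c_j(\kappa/k)k+o(k)$ and the unit vector $a_j(\kappa)$ solve
\begin{equation}
\Re\Sigma(\kappa,\Omega_j^2+ik^3)\,a_j=\Omega_j^2\,a_j. \label{disp}
\end{equation}
Appendix~\ref{appD} shows that there are three such solutions, with the $a_j$ orthonormal up to $O(k^2)$. Put $\Gamma_j=a_j^\dagger\Gamma(\kappa,\Omega_j)a_j$. The positive-frequency solution of Eq.~(\ref{motion}) that starts from $Ja_j$ deviates from an undamped plane wave by
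\begin{equation}
\mathcal E_j(t)=\nn{e^{-it\sqrt{\cL}}Ja_j-e^{-it\Omega_j}Ja_j}^2.
\end{equation}
Let $I_j(\Delta)$ be the spectral weight of $Ja_j$ at frequencies farther than $\Delta$ from $\Omega_j$.

\begin{theorem}\label{thm2}
For $0\le t\le k^{-4+\delta}$ and $\Delta\ge k^{4-\delta}$,
\begin{equation}
\mathcal E_j(t)\le C(k^2+k^4t),\qquad I_j(\Delta)\le C(k^2+k^4/\Delta). \label{upper}
\end{equation}
If in addition $k^2t\to\infty$ and $\Delta/k^2\to0$, then
\begin{equation}
\mathcal E_j(t)=\big[\Gamma_j+o(k^4)\big]\,t,\qquad I_j(\Delta)=\frac{\Gamma_j+o(k^4)}{\pi\Delta}. \label{exact}
\end{equation}
\end{theorem}
The proof is in Appendix~\ref{appD}. The first formula in Eq.~(\ref{exact}) is the initial part of the decay of an amplitude $e^{-\Gamma_jt/2}$. The second is the weight in the wings of a Lorentzian of full width $\Gamma_j$.

The power $k^4$ cannot be improved. The elastic term of Eq.~(\ref{V}) is odd in $q$ and the mass term is even, so their cross term drops out of Eq.~(\ref{Gamma}). The martingale decomposition used in Appendix~\ref{appC} gives $\E(\E[\Delta m|\cF])^2=\sum_x\operatorname{Cov}(m_0,m_x)$. Therefore
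\begin{equation}
\Gamma_j\ge c\,k^4\sum_x\operatorname{Cov}(m_0,m_x),
\end{equation}
and the sum is positive whenever the variance of the mass in a large box grows like its volume.

For pure mass disorder, independent from cell to cell, and isotropic elasticity, Eq.~(\ref{Gamma}) gives $\Gamma_j\simeq\Omega_j^4(c_L^{-3}+2c_T^{-3})\operatorname{Var}(m_0)/12\pi\rho^2$. This is the classical rate of isotope scattering~\cite{klemens}. The elastic term of Eq.~(\ref{V}) has the form of the martingale increment that governs the sample-to-sample variance of an effective conductance~\cite{bsw}. Thus Eq.~(\ref{Gamma}) has the structure proposed by fluctuating elasticity~\cite{schirmacher,kapteijns}, with both the incoming and the outgoing strain carrying the full non-affine relaxation emphasized in Refs.~\onlinecite{szamel,baggioli}.

We next fix the frequency and look at individual modes of a single sample. A mode need not be normalizable, so we view it through a large window $\theta(x/R)$, where $\theta$ is a fixed Lipschitz function supported in the unit ball.

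\begin{theorem}\label{thm3}
Fix $\nu\ge6$. There are nonrandom radii $k_j(\omega,n)=\omega/c_j(n)+o(\omega)$ for which the following holds with probability $1-O(\omega_0^\infty)$. Let $\omega\in[\omega_0,2\omega_0]$, and let $\mathcal S$ be the union of the three shells $\{kn:|k-k_j(\omega,n)|\le\omega^{4-\delta}\}$. For every such $\omega$, every solution of $Hu=\omega^2Mu$ and every $R\in[\omega_0^{-6},\omega_0^{-\nu}]$,
\begin{equation}
\int_{[-\pi,\pi]^3\setminus\mathcal S}\Big|\sum_xe^{-i\kappa\cdot x}\theta(x/R)\,u_x\Big|^2d\kappa\le C\omega^{\delta/3}\sum_{|x|\le2R}|u_x|^2.
\end{equation}
\end{theorem}
The proof is in Appendix~\ref{appE}. It turns the wave-packet picture of Ref.~\onlinecite{wan} into a theorem at low frequency, with a relative radial width of at most $C\omega^{3-\delta}$.

\subsection{Local Excitation}
\begin{theorem}\label{thm4}
Fix $\nu\ge6$. With probability $1-O(\omega_0^\infty)$, every LE with $\omega\in[\omega_0,2\omega_0]$ satisfies, for all $|x_0|\le\omega_0^{-\nu}$,
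\begin{equation}
\sum_{|x-x_0|\le\omega^{-4+\delta}}|u_x|^2\le C\omega^{\delta/5}\sum_x|u_x|^2.
\end{equation}
\end{theorem}
The proof is also in Appendix~\ref{appE}. By the Borel--Cantelli lemma over dyadic $\omega_0$, Theorems~\ref{thm3} and \ref{thm4} hold in almost every sample for all sufficiently low frequencies.

We do not claim that low-frequency LEs exist. If they exist around a given atom, their size is at least $\omega^{-4+\delta}$, to be compared with $\omega^{-5/2+\delta}$ in Ref.~\onlinecite{dg}. This bound diverges as the frequency falls. The association of low frequencies with short decay lengths in Ref.~\onlinecite{wan} therefore does not carry over to these exact modes as $\omega\to0$.

\section{Conclusions}
In a uniformly stable amorphous solid with short-range disorder of any finite strength, a long plane wave remains coherent up to the Rayleigh time $k^{-4}$, apart from an arbitrarily small power. Its initial damping and the wings of its spectral line are given exactly by the static formula (\ref{Gamma}). Each low-frequency CE lies on thin shells in the reciprocal space. An LE around a given atom extends over at least the Rayleigh mean free path, again apart from a small power.

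Two problems remain open. The first is to reach $\delta=0$, since we have proved neither exponential decay at times of order $1/\Gamma_j$ nor the Lorentzian shape of the core of the line. The second is to weaken (H1) and (H2) so as to include the soft local modes and long-range stresses of quenched glasses. In particular, we have not verified the hypotheses for the silicon model of Ref.~\onlinecite{wan}, and our results do not concern the zone-like structure found there at large wave vectors.

\appendix
\section{}\label{appA}
This Appendix controls the response to a change of one variable $\xi_y$. Throughout, $z=\omega^2+i\eta$ with $\omega^{5-\delta}\le\eta\le\omega^2$. We write $\|\cdot\|$ for the $\ell^2$ norm and its operator norm, $|\cdot|$ for finite vectors and matrices, and $\|F\|_p=(\E|F|^p)^{1/p}$. For a strain field we put $\nn{g}=\|g_0\|_2$. For a displacement field, $\nn{u}$ is comparable to $\|u_0\|_2$.

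Let $G=(H-zM)^{-1}$, so that $(\cL-z)^{-1}=GM$. The matrix $G$ is symmetric, and all estimates extend to $\bar z$ by complex conjugation. Let $G_0$ be its value at $z_0=\omega^2+i\omega^2$. Put $\cD u=(Du,\omega u)$, $\cG=\cD G\cD^\dagger$ and $\cG_0=\cD G_0\cD^\dagger$. We have $\cD^\dagger\cD\le C(H+\omega^2M)$, and $\lambda+\omega^2\le3|\lambda-z_0|$ for $\lambda\ge0$. The spectral theorem and the identity $G-G_0=(z-z_0)G_0MG$ then give
\begin{equation}
\|\cG_0\|+\omega\|\cD G_0\|\le C,\qquad \|\cD(G-G_0)f\|\le C\omega\|Gf\|. \label{energy}
\end{equation}
The Combes--Thomas bound~\cite{ct} for bounded matrices of finite range reads
\begin{equation}
|G_{xy}|\le C\eta^{-1}e^{-c\eta|x-y|}. \label{CT}
\end{equation}
Hence $G$ acts on bounded fields and on $\mathcal H_\kappa$. Equations~(\ref{stab}) and (\ref{energy}) hold on $\mathcal H_\kappa$ as well, as one sees by cutting a field off outside a large box and dividing by the volume.

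A change of $\xi_y$ alters $A$, $M$ and the positions only in a block of fixed size around $y$. Let $P_y$ be the projection on this block, and define
\begin{equation}
s_y=\omega^2\|G\cD^\dagger P_y\|^2,\qquad W_{xy}=W_{yx}=\|P_x\cG P_y\|^2.
\end{equation}
The $P_y$ have bounded rank and bounded overlap, so Eq.~(\ref{energy}) gives
\begin{equation}
\sum_xW_{xy}\le C\|\cG P_y\|^2\le C(1+s_y). \label{row}
\end{equation}

Let a prime denote any change of $\xi_y$. Then $H-zM$ changes by $\cD^\dagger\beta\cD$, where $\beta=\beta_1+\beta_2$ is bounded, with $\beta_1=(A'-A)\oplus0$ and $\beta_2=0\oplus z\omega^{-2}(M-M')$. The resolvent identity gives
\begin{equation}
G'\cD^\dagger P_y=G\cD^\dagger P_yN,\qquad G'-G=-G\cD^\dagger P_yN\beta\cD G, \label{change}
\end{equation}
where $N=1-\beta\cG'P_y=(1+\beta\cG P_y)^{-1}$ on the range of $P_y$. Let $T_y$ be the supremum of $\|N\|$ over the new value of $\xi_y$. Always $T_y\le C/\eta$, and there is a constant $c_0>0$ such that
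\begin{equation}
s_y\le c_0\quad\Longrightarrow\quad T_y\le C. \label{T}
\end{equation}
Indeed, $1+\beta_1\cG_0P_y$ has the inverse $1-\beta_1\cD(H'-z_0M)^{-1}\cD^\dagger P_y$, which is bounded as in Eq.~(\ref{energy}). It differs from $1+\beta\cG P_y$ by $\beta_1(\cG-\cG_0)P_y+\beta_2\cG P_y$, whose norm is at most $C\sqrt{s_y}$.

We use two kinds of sources in $\mathcal H_\kappa$. Type I is $f_x=e^{i\kappa\cdot x}b$ with $b\in\mathbb C^{3n_0}$ and $\kappa\in[-\pi,\pi]^3$. Type II is $f=MJb$ with $b\in\mathbb C^3$. For either type, put $u=Gf$ and $\zeta_y=|P_y\cD u|+|b|/\omega$. Since $u'-u=G'(f'-f-\cD^\dagger\beta\cD u)$, we have
\begin{equation}
u'-u=G\cD^\dagger P_y\,g\qquad\text{with }|g|\le CT_y\zeta_y. \label{du}
\end{equation}

The first lemma is due to Marahrens and Otto~\cite{mo}, and we include a proof. Let $\osc_yF$ be the oscillation of $F$ when only $\xi_y$ varies, and let $|\partial F|^2=\sum_y(\osc_yF)^2$.

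\begin{lemma}\label{lsi}
For bounded $F\ge0$, $p\ge1$ and $\vartheta>0$, we have $\|F\|_{2p}\le C(p,\vartheta)\|F\|_2+\vartheta\,\||\partial F|\|_{2p}$.
\end{lemma}
\emph{Proof.} Let $\operatorname{Ent}f^2=\E f^2\log(f^2/\E f^2)$. For a function of one variable, $\log t\le t-1$ gives $\operatorname{Ent}f^2\le\operatorname{Var}(f^2)/\E f^2\le2(\osc f)^2$. Subadditivity of the entropy~\cite{blm} then gives $\operatorname{Ent}f^2\le2\E|\partial f|^2$ in general.

We may assume $\|F\|_{2p}=1$ and $\||\partial F|\|_{2p}\le1/\vartheta$. Since $|\partial F^p|\le p(F+|\partial F|)^p$, we get $\E F^{2p}\log F^{2p}\le Q:=2p^2(1+1/\vartheta)^{2p}$. As $t\log t\ge-1$, the event $F^{2p}>e^{2Q+2}$ contributes at most $1/2$ to $\E F^{2p}$. On its complement $F^{2p}\le e^{2Q+2}F^2$. Hence $\E F^2\ge e^{-2Q-2}/2$. $\square$

The second lemma carries the moment argument for static correctors~\cite{bmn,bo} over to energies close to the spectrum.

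\begin{lemma}\label{mom}
Suppose that $\eta=\omega^2$, or that
\begin{equation}
\|s_0\|_p\le C_p\,\omega^{\delta/2}\quad\text{for every }p. \label{hyp}
\end{equation}
Then, for every $p$ and with new constants,
\[
\|T_0\|_p\le C_p,\qquad \|s_0\|_p\le C_p\E s_0+O(\omega^\infty),\qquad \|\zeta_0\|_p\le C_p\|\zeta_0\|_2.
\]
\end{lemma}
\emph{Proof.} Take $|b|=1$. By Eq.~(\ref{CT}), $s_y$, $T_y$ and $\zeta_y$ are surely bounded by a fixed power of $1/\omega$. Moreover $s_0+T_0\le C$ outside an event of probability $O(\omega^\infty)$. For $\eta=\omega^2$ this holds surely by Eq.~(\ref{energy}). Otherwise it follows from Eqs.~(\ref{hyp}) and (\ref{T}) and Markov's inequality. The exceptional event contributes $O(\omega^\infty)$ to every average below, and the bound on $T_0$ follows.

Let $F_x$ be $\sqrt{s_x}$ or $\zeta_x$. Both fields are stationary. Equations~(\ref{change}) and (\ref{du}) give $\osc_yF_0\le C\sqrt{W_{0y}}\,T_yF_y$ in both cases. By H\"older's inequality, Eq.~(\ref{row}) and stationarity,
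\begin{align*}
\E|\partial F_0|^{2p}&\le C_p\,\E\Big[(1+s_0)^{p-1}\sum_yW_{0y}(T_yF_y)^{2p}\Big]
\le C_p\,\E\sum_yW_{0y}(T_yF_y)^{2p}+O(\omega^\infty)\\
&=C_p\,\E\Big[(T_0F_0)^{2p}\sum_xW_{x0}\Big]+O(\omega^\infty)\le C_p\,\E F_0^{2p}+O(\omega^\infty).
\end{align*}
Lemma~\ref{lsi} with small $\vartheta$ yields $\|F_0\|_{2p}\le C_p\|F_0\|_2+O(\omega^\infty)$. For $\zeta_0\ge1/\omega$ the last term can be absorbed. $\square$

\section{}\label{appB}
We prove that, for every $p$ and all $\omega^{5-\delta}\le\eta\le\omega^2$,
\begin{equation}
\|s_0\|_p\le C_p\,\varepsilon^2,\qquad \varepsilon^2:=\omega^2+\omega^5/\eta. \label{key}
\end{equation}
In Steps 1--4 we assume Eq.~(\ref{hyp}) at the given $z$, so that $\sigma:=(\omega^2+\|s_0\|_2)^{1/2}$ tends to zero. Step 5 removes the assumption by descending in $\eta$, as in the local laws for random matrices~\cite{bk}. We may enlarge $K$. Wherever $K$ is chosen large below, the constant it must dominate does not depend on $K$.

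\emph{Step 1: the response is nearly a plane wave.} For a source of either type put $Z=\nn{u}+|b|/\omega^2$. Equation~(\ref{energy}) and Lemma~\ref{mom} give
\begin{equation}
\|\zeta_0\|_p\le C_p\,\omega Z. \label{zeta}
\end{equation}
The Efron--Stein inequality $\operatorname{Var}F\le\E|\partial F|^2$~\cite{blm}, Eq.~(\ref{du}) and stationarity give
\begin{equation}
\nn{u-\E u}^2\le C\,\E\sum_y\|P_0G\cD^\dagger P_y\|^2T_y^2\zeta_y^2\le C\omega^{-2}\,\E[s_0T_0^2\zeta_0^2]\le C\sigma^2Z^2. \label{var}
\end{equation}
Write $\E u_x=e^{i\kappa\cdot x}(\bar v,\bar w)$. Averaging $Du$ gives $k|\bar v|+|\bar w|\le C\nn{Du}\le C\omega Z$. For $k\ge K\omega$ this and Eq.~(\ref{var}) give $\nn{u}\le C(\sigma+1/K)Z$. With $K$ large,
\begin{equation}
Z\le C|b|/\omega^2\qquad(k\ge K\omega). \label{far}
\end{equation}
For $k\le K\omega$ we get instead $\nn{u-J\bar v}\le C\sigma Z$. Since $JJ^\dagger$ is an orthogonal projection,
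\begin{equation}
\nn{u-JJ^\dagger u}\le C\sigma Z\qquad(k\le K\omega). \label{pw}
\end{equation}

Now let $k\le K\omega$ and $u=\chi a$, which is of type II with $b=(\Sigma-z)a$. From $b=J^\dagger(\cL-z)u$ and $\nn{DJa'}\le Ck|a'|$ we get $|b|\le C\omega\nn{\cD u}$. Testing the equation for $u$ with $u$ gives
\[
\nn{\cD u}^2\le C\omega^2\nn{u}^2+C|b|\,\nn{u}\le C\omega\nn{u}\,\nn{\cD u}.
\]
Thus $|b|\le C\omega^2\nn{u}$ and $Z\le C\nn{u}$. As $J^\dagger u=a$, Eqs.~(\ref{pw}) and (\ref{zeta}) yield
\begin{equation}
\nn{\psi a}\le C\sigma|a|,\qquad Z\le C|a|,\qquad \|\zeta_0\|_p\le C_p\,\omega|a|. \label{psi}
\end{equation}
Here $\bar v=a+O(\sigma|a|)$, so $(u,\cL u)\ge c\nn{Du}^2\ge ck^2|a|^2$. With $S=\Re\Sigma$, Eq.~(\ref{ward}) now gives
\begin{equation}
|\Sigma|\le Ck\omega,\qquad S\ge ck^2-C\sigma^2\omega^2,\qquad |\Im\Sigma|\le C\sigma^2\eta. \label{S}
\end{equation}
For a source of type I we have the identity
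\begin{equation}
J^\dagger u=\bar G\,\chi_{\bar z}^\dagger M^{-1}f. \label{Ju}
\end{equation}
Together with Eqs.~(\ref{far}) and (\ref{pw}), it shows that for all $\kappa$
\begin{equation}
Z\le C\big(\omega^{-2}+\mathbf 1_{k\le K\omega}|\bar G(\kappa,z)|\big)|b|\qquad\text{(type I)}. \label{symbol}
\end{equation}

\emph{Step 2: a scaling identity.} We claim that, along any ray $\kappa=kn$ with $k\le K\omega$,
\begin{equation}
k\,\partial_k\Sigma=2\Sigma+O(\sigma\omega^2). \label{euler}
\end{equation}
The auxiliary oscillators play no part here. Let $X$ multiply $r_l$ by $i\kappa\cdot R_l$. Then $e^{\tau X}$ maps $\mathcal H_\kappa$ unitarily onto $\mathcal H_{(1+\tau)\kappa}$ and maps plane waves to plane waves. Hence $\bar G((1+\tau)\kappa,z)=J^\dagger(\cL_\tau-z)^{-1}J$, where $\cL_\tau=e^{-\tau X}\cL e^{\tau X}$ has the form
\[
(\tilde u,\cL_\tau u)=\rho^{-1}\E\,h_0(e^{\tau X}\tilde u,e^{\tau X}u).
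\]
Take $u=\chi_za$ and $\tilde u=\chi_{\bar z}a'$ with unit vectors $a,a'$. Differentiation at $\tau=0$ gives
\[
a'^\dagger(k\partial_k\Sigma)a=\rho^{-1}\E\big[h_0(\tilde u,Xu)+h_0(X\tilde u,u)\big].
\]
On the atoms that enter $h_0$, Eq.~(\ref{psi}) gives $(Xu)_l=(Ja)_l-a+O(\sigma\omega)$ in mean square. The form $h_0$ annihilates the translation $a$. Its dependence on $\tilde u$ is only through $D\tilde u$, which is $O(\omega)$ in mean square. The first term therefore equals $(\tilde u,\cL Ja)+O(\sigma\omega^2)$. By Eq.~(\ref{ward}) and $\Sigma(\bar z)^\dagger=\Sigma(z)$, this is $a'^\dagger\Sigma a+O(\sigma\omega^2)$. The second term is treated in the same way, and Eq.~(\ref{euler}) follows.

\emph{Step 3: the poles of $\bar G$.} By Eq.~(\ref{S}) there is $c_*>0$ such that $|\Sigma|\le\omega^2/2$, and so $|\bar G|\le2\omega^{-2}$, for $k\le c_*\omega$. For $K$ large, $S>\omega^2$ at $k=K\omega$. On $[c_*\omega,K\omega]$ the matrix $S/k^2$ has Lipschitz constant $C\sigma/\omega$ by Eq.~(\ref{euler}), while $\omega^2/k^2$ decreases with slope at least $c/\omega$. Hence the $j$-th eigenvalue of $S$ equals $\omega^2$ at exactly one point $k_j=k_j(\omega,n)$.

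Choose unit vectors $p_j$ with $S(k_j)p_j=\omega^2p_j$, orthogonal when the $k_j$ coincide. The relation
\begin{equation}
\omega^2(k_i^{-2}-k_j^{-2})\,p_i^\dagger p_j=p_i^\dagger\big[S(k_i)/k_i^2-S(k_j)/k_j^2\big]p_j \label{orth}
\end{equation}
shows that they are orthonormal up to $O(\sigma)$. Put $d_j=\omega^2k^2/k_j^2-z$, so that $|d_j|\ge c(\omega|k-k_j|+\eta)$. The Lipschitz bound and Eq.~(\ref{S}) give $(\Sigma-z)p_j=d_j[p_j+O(\sigma)]$. Inverting these three relations,
\begin{equation}
\bar G(kn,z)=\sum_{j=1}^3\frac{p_j\,[p_j+O(\sigma)]^\dagger}{\omega^2k^2/k_j^2-z},\qquad c_*\omega\le k\le K\omega. \label{pole}
\end{equation}
In particular,
\begin{equation}
\int_0^{K\omega}\big(|\bar G(kn,z)|^2+\omega^{-4}\big)\,dk\le\frac C{\omega\eta}. \label{radial}
\end{equation}

\emph{Step 4: the mean of $s_0$.} Let $s_0^\circ$ denote $s_0$ at $\eta=\omega^2$. Let $\Pi$ be the Fourier projection of $\ell^2$ on $k\le K\omega$. Since $\|(1-\Pi)f\|\le C\|Df\|/K\omega$, Eq.~(\ref{energy}) gives
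\begin{equation}
\omega\|(1-\Pi)G\cD^\dagger P_0\|\le\sqrt{s_0^\circ}+CK^{-1}\sqrt{s_0}. \label{high}
\end{equation}
For large $K$ it follows that $s_0\le Cs_0^\circ+C\omega^2\|\Pi G\cD^\dagger P_0\|^2$. Plancherel's theorem and the symmetry of $G$ give
\[
\E\|\Pi G\cD^\dagger P_0\|^2\le C\int_{k\le K\omega}\sup_{|b|=1}\nn{\cD Ge^{i\kappa\cdot x}b}^2\,d\kappa\le C\omega^3/\eta,
\]
where the last step uses Eqs.~(\ref{zeta}), (\ref{symbol}) and (\ref{radial}).

To bound $s_0^\circ$, let $u=G_0e^{i\kappa\cdot x}b$ with $|b|=1$. Testing its equation with $u$ gives $\nn{\cD u}^2\le C|\E u_0|\le C\nn{Du}/k$, so $\nn{\cD u}\le C/k$. The function $k^{-2}$ is integrable in three dimensions. Plancherel's theorem over all of $[-\pi,\pi]^3$ thus gives $\E s_0^\circ\le C\omega^2$, without any use of Eq.~(\ref{hyp}). Altogether $\E s_0\le C\varepsilon^2$. By Lemma~\ref{mom}, Eq.~(\ref{hyp}) implies Eq.~(\ref{key}) at the same $z$.

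\emph{Step 5: induction.} At $\eta=\omega^2$, Eq.~(\ref{key}) follows from Lemma~\ref{mom} and $\E s_0^\circ\le C\omega^2$. Suppose that it holds at $\eta$, and let $\max(\eta\omega^{\delta/4},\omega^{5-\delta})\le\eta'\le\eta$. The spectral theorem gives $s_0(\eta')\le C(\eta/\eta')^2s_0(\eta)$. Since $\varepsilon^2\le2\omega^\delta$, Eq.~(\ref{hyp}) holds at $\eta'$, and hence so does Eq.~(\ref{key}). At most $12/\delta$ such steps cover the whole range.

This proves Eq.~(\ref{key}). All estimates of Steps 1--4 now hold with $\varepsilon$ in place of $\sigma$, for every sufficiently large fixed $K$. Equation~(\ref{psi}) gives the first part of Eq.~(\ref{bound}).

\section{}\label{appC}
We first identify the local strain of a long wave. This is a standard argument of qualitative homogenization~\cite{jko}.

\begin{lemma}\label{strain}
Let $\omega\to0$, $k\le K\omega$ and $|a|\le C$. Let $u\in\mathcal H_\kappa$ satisfy $\nn{u-Ja}\to0$ and $\nn{Hu}\le C\omega^2$. Then $\|(Du-i\gamma_{\kappa,a})_x\|_2=o(\omega)$ for each fixed $x$.
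\end{lemma}
\emph{Proof.} It suffices to consider sequences along which $\kappa/\omega$ and $a$ converge. Let $\ell$ and $\gamma$ belong to the limits. Given $0<\vartheta<1$, choose $\varphi\in\mathcal H_0$ with $\nn{D\ell+D\varphi-\gamma}\le\vartheta$. Put $\tilde u=Ja+i\omega e^{i\kappa\cdot x}\varphi$ and $d=u-\tilde u$. Then $\nn{d}\to0$, and $D\tilde u/i\omega\to D\ell+D\varphi$ in mean square at each site. Also $\nn{Du}^2\le C\nn{u}\,\nn{Hu}\le C\omega^2$.

Along a subsequence, $Dd/i\omega$ converges weakly to a stationary field $p$, with $\nn p\le C$ uniformly in $\vartheta$. Its gradient component $\tilde p$ is curl free. It has mean zero, because the mean of the gradient component of $Dd$ is $O(k\nn d)$. By ergodicity,
\[
\nabla(\tau+\nabla^\dagger\nabla)^{-1}\nabla^\dagger\tilde p=\nabla^\dagger\nabla(\tau+\nabla^\dagger\nabla)^{-1}\tilde p\to\tilde p\qquad(\tau\downarrow0),
\]
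so $p\in\mathcal P$. Now Eq.~(\ref{stab}) gives
\[
c\nn{Dd}^2\le\E[d_0^\dagger(Hu)_0]-\E[(Dd)_0^\dagger(AD\tilde u)_0].
\]
The first average is $o(\omega^2)$. The second, divided by $\omega^2$, tends to $\E[p_0^\dagger(A(D\ell+D\varphi))_0]$, which is $O(\vartheta)$ by Eq.~(\ref{relax}). Letting $\vartheta\to0$ proves the lemma. $\square$

The lemma applies to $u=\chi a$, by Eqs.~(\ref{chi}), (\ref{psi}) and (\ref{S}). Inserting it in $\Sigma=J^\dagger\cL\chi$ and using Eq.~(\ref{relax}) gives $\Sigma=\Lambda+o(\omega^2)$, which completes Eq.~(\ref{bound}). Equation~(\ref{S}) then shows that $\Lambda\ge ck^2$, and it follows that $k_j=\omega/c_j(n)+o(\omega)$. Equation~(\ref{psi}) and Fatou's lemma show that $\gamma$ has all moments.

We turn to Eq.~(\ref{rayleigh}). Now $\eta/\omega^3\to0$, so $\omega=o(\varepsilon)$ and $\eta\varepsilon^2\sim\omega^5$. Let $|a|=1$, $u=\chi a=(v,w)$ and $\tilde v=v-\E v$. A prime refers to the replacement of one variable by an independent copy.

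\emph{Step 1: reduction to a variance.} We have $u=J\bar v+(\tilde v,0)+O(\omega)$ in $\mathcal H_\kappa$, and $\psi a=(1-JJ^\dagger)u$. Hence
\[
\nn{\psi a}^2=\rho^{-1}\E[m_0|\tilde v_0|^2]-\rho^{-2}|\E[m_0\tilde v_0]|^2+o(\varepsilon^2).
\]
By Eqs.~(\ref{du}), (\ref{key}) and (\ref{psi}), $\E\|u-u'\|^2\le C\varepsilon^2$. Comparing $v_0-v_0'$ with the average of $v-v'$ over a cube of side $L$ gives $\|v_0-v_0'\|_2\le CL^{-3/2}\varepsilon+CL\omega$. Since $L$ is arbitrary, $\|v_0-v_0'\|_2=o(\varepsilon)$. Replacing the finitely many variables on which $m_0$ depends thus changes $\tilde v_0$ by $o(\varepsilon)$ and makes it independent of $m_0$. Therefore
\begin{equation}
\nn{\psi a}^2=\E|\tilde v_0|^2+o(\varepsilon^2). \label{tovar}
\end{equation}

\emph{Step 2: martingale decomposition.} Reveal the $\xi_y$ in lexicographic order. The martingale differences of a square-integrable function are orthogonal, and they sum to the function minus its mean. This is clear for functions of finitely many variables and extends by density. We use stationarity to move the revealed variable to the origin and then apply Plancherel's theorem. With the prime referring to $\xi_0$,
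\begin{equation}
\E|\tilde v_0|^2=\int_{[-\pi,\pi]^3}\frac{dq}{(2\pi)^3}\,\E\big|\E[\Phi(q)|\cF]\big|^2,\qquad \Phi(q)=\sum_xe^{-iq\cdot x}(v_x-v_x'). \label{mart}
\end{equation}
Fix a large $K'$. By Eqs.~(\ref{du}) and (\ref{high}), the region $|q|>K'\omega$ contributes at most $C(\omega+\varepsilon/K')^2$, with $C$ independent of $K'$.

\emph{Step 3: the amplitude.} Let $|q|\le K'\omega$ and $\bar G=\bar G(q,z)$. Note that $|\bar G|\ge c\omega^{-2}$ by Eq.~(\ref{S}). For a unit vector $b\in\mathbb C^3$ put $U=G'^\dagger e^{iq\cdot x}(b,0)$ and $\alpha=\rho^{-1}\bar G^\dagger b$. With $f=MJ[\Sigma(\kappa,z)-z]a$, we have exactly
\begin{equation}
b^\dagger\Phi(q)=\langle U,\,f-f'+z(M-M')u\rangle-\langle DU,(A-A')Du\rangle. \label{Phi}
\end{equation}
Both products involve only the block around the origin.

The field $U$ is a response of type I at $\bar z$ in the primed sample. Equations~(\ref{pw}), (\ref{Ju}) and (\ref{symbol}) give $\nn{U-J\alpha}\le C\varepsilon|\bar G|$, and its equation gives $\nn{H'U}\le C\omega^2|\bar G|$. So Lemma~\ref{strain} applies to $U/|\bar G|$. On the block, and uniformly in $q$,
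\begin{gather*}
U=(\alpha,0)+o(|\bar G|),\qquad DU=i\gamma'_{q,\alpha}+o(\omega|\bar G|),\\
u=(a,0)+o(1),\qquad Du=i\gamma_{\kappa,a}+o(\omega).
\end{gather*}
These relations hold in $\|\cdot\|_2$. They also hold in $\|\cdot\|_4$, by interpolation with the eighth moments in Eq.~(\ref{zeta}). Moreover $f-f'=(M-M')((\Sigma-z)a,0)+O(\omega^3)$. The first product in Eq.~(\ref{Phi}) is therefore $\Delta m\,\alpha^\dagger\Lambda(\kappa)a+o(\omega^2|\bar G|)$. Comparing with Eq.~(\ref{V}), we find in mean square
\begin{equation}
\E[\Phi(q)|\cF]=-\bar G(q,z)V(q,\kappa)a+o(\omega^2|\bar G|).
\end{equation}
By Eq.~(\ref{radial}), the error contributes $o(\varepsilon^2)$ to Eq.~(\ref{mart}).

\emph{Step 4: the radial integral.} Fix a direction $n$ and put $y(q)=V(qn,\kappa)a$ for $q>0$. This function is affine in $q$ and is $O(\omega^2)$ in mean square. The function $\eta/|d_j|^2$ concentrates at $k_j$, with width $O(\eta/\omega)=o(\omega)$ and integral asymptotic to $\pi k_j/2\omega^2$. The range $q\le c_*\omega$ contributes $O(\eta\omega^3)$ below. Hence Eq.~(\ref{pole}) gives
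\[
\eta\int_0^{K'\omega}\E|\bar G(qn,z)y(q)|^2q^2dq=\sum_j\frac{\pi k_j^3}{2\omega^2}\,\E|p_j^\dagger y(k_j)|^2+o(\omega^5).
\]
By Eq.~(\ref{bound}), every limit point of $(p_1,p_2,p_3)$ is an orthonormal eigenbasis of $\Lambda(n)$. The limiting sum does not depend on the basis chosen in a degenerate eigenspace. We may thus replace $p_j$ by $e_j(n)$ and $k_j$ by $\omega/c_j(n)$. We integrate over $n$, with Eq.~(\ref{radial}) as the dominating bound, and then let $K'\to\infty$. Equations~(\ref{tovar}) and (\ref{mart}) give $\eta\nn{\psi a}^2=\omega\,a^\dagger\Gamma a+o(\omega^5)$. By Eq.~(\ref{ward}) this is Eq.~(\ref{rayleigh}), and Theorem~\ref{thm1} is proved.

\section{}\label{appD}
We prove Theorem~\ref{thm2}, using Theorem~\ref{thm1} with $\delta/2$ in place of $\delta$. When $\Re z$ is comparable to $k^2$, Eqs.~(\ref{ward}) and (\ref{bound}) give
\begin{equation}
|\partial_z\Sigma|\le C(k^2+k^5/\Im z). \label{dz}
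\end{equation}
Let $E/k^2$ range over a compact interval of $(0,\infty)$ that contains all $c_j^2$ in its interior. The $j$-th eigenvalue of $\Re\Sigma(\kappa,E+ik^3)$ is $c_j^2k^2+o(k^2)$ and has Lipschitz constant $Ck^2$ in $E$. It therefore has a unique fixed point $\Omega_j^2$, which solves Eq.~(\ref{disp}). We choose the $a_j$ orthogonal when the $\Omega_j$ coincide. The argument of Eq.~(\ref{orth}) gives $a_i^\dagger a_j=O(k^2)$ in the other cases.

Drop the index $j$. Let $\mu$ be the spectral measure of $\cL$ in the state $Y=(\cL-\Omega^2)Ja$. Equation~(\ref{chi}) gives
\begin{equation}
(\cL-z)^{-1}Y=-\psi a+(\cL-z)^{-1}J[\Sigma(\kappa,z)-\Omega^2]a. \label{Y}
\end{equation}
Take $z=\Omega^2+\eta\tau$, with $\tau$ fixed in the upper half plane and $ck^{5-\delta}\le\eta\le k^3$. Integrate Eq.~(\ref{dz}) from $\Omega^2+ik^3$, where $|\Im\Sigma|\le Ck^5$, to $z$. This gives $|(\Sigma-\Omega^2)a|\le Ck^5|\log k|$. The last term of Eq.~(\ref{Y}) is thus $O(k^5|\log k|/\eta)=o(\sqrt{k^5/\eta})$. By Theorem~\ref{thm1},
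\begin{equation}
\int\frac{\Im z\;d\mu(\lambda)}{|\lambda-z|^2}\le Ck^5,\qquad\text{and the integral equals }\Omega\Gamma_j+o(k^5)\text{ if }\eta/k^3\to0. \label{poisson}
\end{equation}
On the other hand, the spectral theorem gives
\begin{equation}
\mathcal E(t)=\int\frac{4\sin^2[t(\sqrt\lambda-\Omega)/2]}{(\lambda-\Omega^2)^2}\,d\mu,\qquad
I(\Delta)=\int_{|\sqrt\lambda-\Omega|>\Delta}\frac{d\mu}{(\lambda-\Omega^2)^2}. \label{EI}
\end{equation}
Choose $\eta=\min(k^3,\Omega/t)$ in the first case and $\eta=\min(k^3,\Omega\Delta)$ in the second. Since $|\sqrt\lambda-\Omega|\le|\lambda-\Omega^2|/\Omega$, both integrands are at most $C/|\lambda-\Omega^2-i\eta|^2$. Equation~(\ref{poisson}) with $\tau=i$ proves Eq.~(\ref{upper}).

For Eq.~(\ref{exact}) we have $\eta/k^3\to0$. Put $x=(\lambda-\Omega^2)/\eta$, and let $\tilde\mu$ be the image of $\mu/(\eta k^5)$. Pass to a subsequence on which $\Omega\Gamma_j/k^5\to g$. By Eq.~(\ref{poisson}), $\int\Im\tau\,|x-\tau|^{-2}d\tilde\mu\to g$ for every $\tau$. The measures $d\tilde\mu/(1+x^2)$ have bounded mass on $\mathbb R\cup\{\infty\}$. By the uniqueness of the Herglotz representation, they converge weakly to $g\,dx/\pi(1+x^2)$, with no mass at infinity.

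After multiplication by $\eta^2$, the integrands in Eq.~(\ref{EI}) are bounded by $C/(1+x^2)$. They tend to $4\sin^2(x/4)/x^2$ and $\mathbf 1_{|x|>2}/x^2$, locally uniformly away from $x=\pm2$. These two functions have integrals $\pi$ and $1$. Hence $\mathcal E=[\Omega\Gamma_j+o(k^5)]/\eta$ and $I=[\Omega\Gamma_j+o(k^5)]/\pi\eta$, which is Eq.~(\ref{exact}).

\section{}\label{appE}
We prove Theorems~\ref{thm3} and \ref{thm4}. The use of matrix concentration to confine eigenfunctions in the reciprocal space follows the idea of Ref.~\onlinecite{bdh1}. Take $\eta=\omega^{5-\delta/2}$, so that $\varepsilon^2\le2\omega^{\delta/2}$. We apply Appendix~\ref{appB} with $\delta/2$ in place of $\delta$ and let $k_j(\omega,n)$ be the radii in Eq.~(\ref{pole}).

\emph{Concentration of $G$.} We use the matrix Efron--Stein inequality of Paulin, Mackey and Tropp~\cite{pmt}. Let $X$ be a bounded Hermitian matrix function of independent variables, and let $X^{(y)}$ be its value when variable $y$ is replaced by an independent copy. For integers $p\ge1$,
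\begin{equation}
\E\operatorname{tr}(X-\E X)^{2p}\le[2(2p-1)]^p\,\E\operatorname{tr}\mathcal V^p,\qquad \mathcal V=\tfrac12\sum_y\E[(X-X^{(y)})^2|\xi].
\end{equation}
It extends to countably many variables by conditioning on finitely many and using Jensen's inequality.

Let $B$ be the ball of radius $4\omega_0^{-\nu}$ about the origin. Let $X$ be the Hermitian matrix with off-diagonal blocks $\mathbf 1_BG\mathbf 1_B$ and its adjoint. By Eq.~(\ref{change}),
\[
(G'-G)^\dagger(G'-G)\le C\omega^{-2}s_yT_y^2\;G^\dagger\cD^\dagger P_y\cD G.
\]
The product in the opposite order is the complex conjugate of this one. Equation~(\ref{energy}) gives $\|\cD G\|\le C\omega/\eta$. By Eq.~(\ref{CT}), the sites $y$ outside $2B$ contribute $O(\omega^\infty)$ to $\mathcal V$. Thus
\[
\|\mathcal V\|\le C\eta^{-2}\max_{y\in2B}s_yT_y^2+O(\omega^\infty).
\]
Equation~(\ref{key}) now gives $\E\|X-\E X\|^{2p}\le C_p|B|^2(\varepsilon/\eta)^{2p}$. Since $p$ is arbitrary, we have with probability $1-O(\omega_0^\infty)$
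\begin{equation}
\eta\,\|\mathbf 1_B(G-\E G)\mathbf 1_B\|\le C\omega^{\delta/5}. \label{conc}
\end{equation}
As $\|\partial_zG\|\le C\eta^{-2}$, a union bound over a grid of spacing $\omega_0^{10}$ makes this hold for all $\omega\in[\omega_0,2\omega_0]$ at once. We work on this event.

\emph{Proof of Theorem~\ref{thm3}.} The operator $\E G$ is a convolution. By Eqs.~(\ref{symbol}) and (\ref{pole}), its Fourier symbol outside $\mathcal S$ is at most $C\omega^{\delta-5}=C\omega^{\delta/2}/\eta$. Let $\theta_R$ denote multiplication by $\theta(x/R)$, and put $f=\theta_Ru$. The equation for $u$ gives
\[
f=-i\eta\,(\E G)Mf-i\eta\,(G-\E G)Mf+G[H,\theta_R]u.
\]
We measure the three terms in units of $(\sum_{|x|\le2R}|u_x|^2)^{1/2}$. The part of the first with wave vectors outside $\mathcal S$ has norm at most $C\omega^{\delta/2}$. The second has norm at most $C\omega^{\delta/5}$, by Eq.~(\ref{conc}) inside $B$ and Eq.~(\ref{CT}) outside. The third has norm at most $C/R\eta\le C\omega$. Squaring the sum proves the theorem.

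\emph{Proof of Theorem~\ref{thm4}.} Let $R=\omega^{-4+\delta}$, and let $f$ be supported within distance $R$ of $x_0$. Let $\hat f$ be its Fourier transform with the origin at $x_0$. Since $\Im G=\eta G^\dagger MG$, Eq.~(\ref{symbol}) bounds the symbol of $\eta\Im\E G$ by $C\eta^2(\omega^{-4}+\mathbf 1_{k\le K\omega}|\bar G|^2)$. The one-dimensional Sobolev inequality along each ray gives
\[
\omega^2\int_{S^2}dn\sup_{c_*\omega\le k\le K\omega}|\hat f(kn)|^2\le C\big(\omega^{-1}\|\hat f\|^2+\|\hat f\|\,\|\nabla\hat f\|\big)\le CR\|f\|^2.
\]
With Eq.~(\ref{radial}), and $|\bar G|\le2\omega^{-2}$ for $k\le c_*\omega$, this yields
\[
\eta\langle f,(\Im\E G)f\rangle\le C(\eta^2\omega^{-4}+\eta R/\omega)\|f\|^2\le C\omega^{\delta/2}\|f\|^2.
\]
By Eq.~(\ref{conc}), $\eta\langle f,(\Im G)f\rangle\le C\omega^{\delta/5}\|f\|^2$. For an LE of frequency $\omega$, the spectral theorem gives
\[
|\langle f,u\rangle|^2\le\langle u,Mu\rangle\;\eta\langle f,(\Im G)f\rangle.
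\]
Taking for $f$ the restriction of $u$ to the ball of radius $R$ about $x_0$ proves the theorem.

\end{document}
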